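# The capacity of the relay channel has no single-letter formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the capacity of the three-node discrete memoryless relay channel is not given by any single-letter formula with bounded auxiliary alphabets. This remains true if the formula may use a fixed number of channel letters and any alternation of maxima and minima. For one fixed set of alphabets, the positive integers are first-order definable from the capacity function, and Wilkie's theorem on the real exponential field then excludes every such formula. We prove the same for the three-user interference channel and the three-receiver broadcast channel. We also give a single interference channel whose capacity region has no such description. The main tool is a spectral constraint on correlated sequences that survives sublinear side information.

## 1. Introduction

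### 1.1 The problem and previous results

A discrete memoryless relay channel is a transition law $p(y,y_r\mid x,x_r)$ on finite alphabets. The relay's input at time $i$ is a function of its earlier observations. The capacity $C$ is the supremum of rates achievable with vanishing average error probability.

Finding a formula for $C$ has been open since van der Meulen introduced the model in 1971 [1]. Körner [2] raised the general question of what a single-letter solution is and whether one always exists. The best previous results are of four kinds.

- **Bounds and special cases.** Cover and El Gamal [3] gave the cutset, decode-forward and compress-forward bounds and solved the degraded case. The cutset bound is not always tight [4], and El Gamal, Gohari and Nair strengthened it [5]. A general formula proposed in 2026 [6] was refuted by Shiu [7].
- **Failure of particular formulas.** The Han–Kobayashi region [8], three-receiver superposition coding [9] and Marton's region [10] are suboptimal. Such results leave room for better formulas.
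- **Impossibility results.** Agarwal [11], using a theorem of Elkouss and Pérez-García [12], excluded a class of finite-letter formulas for channels with memory. He speculated that the same holds for memoryless networks and left this open. Li [13] proved network coding undecidable. That result concerns networks of unbounded size and does not exclude a formula for each fixed size.
- **Unbounded auxiliary alphabets.** Li [14] expressed relay capacity by a first-order formula whose random variables have unbounded alphabets. The theory he uses interprets true arithmetic.

To our knowledge, finite-letter formulas had not been excluded for any discrete memoryless network with fixed alphabets.

### 1.2 What counts as a formula

A subset of $\mathbb R^m$ is *definable in* $\mathbb R_{\exp}$ if it is described by a finite formula using real constants, $+,\times,<,\exp$, Boolean connectives and quantifiers over reals. A structure on $\mathbb R$ is *o-minimal* if each definable subset of $\mathbb R$ is a finite union of points and intervals. Wilkie [15] proved that $\mathbb R_{\exp}$ is o-minimal. Call a set or function **tame** if it is definable in some o-minimal expansion of $\mathbb R_{\exp}$.

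Fix the channel alphabets. A joint law of finitely many variables on bounded alphabets is a finite list of reals. Entropies, Markov constraints, suprema, infima, closures and convex hulls are all definable. Hence every single-letter or fixed multi-letter expression with bounded auxiliary alphabets is tame. This includes all characterizations in the sense of [11].

### 1.3 Results

Logarithms are to base 2. For $\lambda>0$ put
$$\Psi(\lambda)=\max_{k\in\{0,1,2,\dots\}}(k-\lambda)(2/3)^k .$$

**Theorem 1.** There are explicit relay channels $\mathcal N(\gamma,\lambda,\mu)$, defined for $\lambda,\mu>0$ and small $\gamma>0$, with
$$(|\mathcal X|,|\mathcal X_r|,|\mathcal Y_r|,|\mathcal Y|)=(96,3,2,72),$$
such that
$$C(\mathcal N(\gamma,\lambda,\mu))=\tfrac32+\log3+o(\gamma)\ \text{ as }\gamma\to0\quad\Longleftrightarrow\quad \mu\ge\Psi(\lambda). \tag{1}$$
Consequently, relay capacity on these alphabets is not a tame function of the transition probabilities.

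**Theorem 2.** For suitable fixed alphabets, the set of pairs (channel, rate vector in its capacity region) is not tame for:

- (a) the three-user interference channel;
- (b) the three-receiver broadcast channel with one message for all receivers and one for receivers 1 and 2.

**Theorem 3.** There is an eight-user interference channel with dyadic transition probabilities whose capacity region is not a tame subset of $\mathbb R^8$.

For the channel in Theorem 3, even finite auxiliary alphabets chosen specially for that channel do not suffice.

### 1.4 The idea

We start from two techniques that Murin, Dabora and Gündüz [16] use for correlated sources over relay networks. The first is correlation-preserving mapping, due to Cover, El Gamal and Salehi [17]. The second, due to Witsenhausen [18] and Kang and Ulukus [19], constrains separately computed channel inputs through the singular values of the sources' joint law.

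We let the source's input and the relay's observation play the role of the correlated sources. For a uniform binary string and a copy that reveals each bit with probability $s$, the squared singular values are $1,s,s^2,\dots$. The value $s^k$ is attained by parities of $k$ bits. The converse in [16] uses the second singular value. We use the whole spectrum, and build a channel whose capacity detects that $k$ is an integer. This discreteness has also been used in secure non-interactive simulation [20].

The obstacle is that the spectral method needs i.i.d. sequences, as [16] points out, whereas a codeword is at best approximately i.i.d. Section 2 overcomes this.

**Notation.** All random variables take finitely many values, and $h$ is the binary entropy function. For random vectors of length $n$, put $\langle V,V'\rangle=\frac1n\sum_i\mathbb E V_iV_i'$, with norm $\|\cdot\|$. Conditional expectations are orthogonal projections for this inner product.

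An *$s$-random set* $R\subseteq[n]$ contains each index independently with probability $s$. We write $B[s]=(R,B_R)$ for the output of an erasure channel with such an independent pattern. For $\xi\in[-1,1]$, Pinsker's inequality gives
$$\mathbb E\big(\mathbb E[\xi\mid X,Y]-\mathbb E[\xi\mid Y]\big)^2\le 2I(\xi;X\mid Y). \tag{2}$$

## 2. A spectral constraint that survives side information

The first lemma combines the pinning method [21, 22] with the energy-increment argument familiar from regularity lemmas.

**Lemma 4.** For every $L$ and $\varepsilon>0$ there is $\Gamma$ with the following property. Let $B\in\{\pm1\}^n$, $V\in[-1,1]^n$ and $Q_0$ be jointly distributed. Suppose $Q_0$ determines a partition of $[n]$ into $L$ labelled, possibly empty, blocks. For $S\subseteq[L]$, let $B^S$ consist of the coordinates of $B$ in the blocks labelled by $S$. Then one can adjoin $W$ with
$$I(W;Q_0,B,V)\le\Gamma\,\big(n-H(B\mid Q_0)\big)$$
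such that the vectors $v^S=\mathbb E[V\mid Q_0,W,B^S]$ satisfy
$$\big|\langle v^S,v^{S'}\rangle-\|v^{S\cap S'}\|^2\big|\le\varepsilon\qquad\text{for all }S,S'. \tag{3}$$

*Proof.* Put $\kappa=\varepsilon/4$. We enlarge a variable $Q$, initially $Q_0$, in rounds. Write $\Delta=n-H(B\mid Q)$ and $v^S=\mathbb E[V\mid Q,B^S]$. Suppose (3) fails for $S,S'$, and let $S_0=S\cap S'$.

Let $\nu$ be the expected length of $B^{S'\setminus S}$. Its entropy given $(Q,B^{S_0})$ is at most $\nu$. Its entropy given $Q$ and all other coordinates is at least $\nu-\Delta$. Therefore
$$I(B^S;B^{S'}\mid Q,B^{S_0})\le\Delta .$$

Using fresh randomness, draw $r=\lfloor\Delta/\kappa^2\rfloor+1$ samples $\zeta_t=(i_t,\xi_t)$. Here $i_t$ is uniform in $[n]$, and $\xi_t$ is a sign with conditional mean $v^S_{i_t}$. The samples depend on the old variables only through $(Q,B^S)$, so
$$\sum_{t=1}^r I(\zeta_t;B^{S'}\mid Q,B^{S_0},\zeta_1,\dots,\zeta_{t-1})\le\Delta .$$
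Choose $t$ whose term is at most $\kappa^2$, and set $Q'=(Q,\zeta_1,\dots,\zeta_{t-1})$. Let $P_T$ denote conditional expectation given $(Q',B^T)$, and let $u^T=P_TV$. By (2), $\|P_{S'}v^S-P_{S_0}v^S\|\le2\kappa$. Pairing with $V$ gives
$$|\langle v^S,u^{S'}\rangle-\langle v^S,u^{S_0}\rangle|\le2\kappa .$$

If $\|u^T-v^T\|\le\kappa$ for all $T$, then $\langle v^S,v^{S'}\rangle$ is within $4\kappa$ of $\langle v^S,v^{S_0}\rangle=\|v^{S_0}\|^2$. This contradicts the choice of $S,S'$. Since $\|u^T-v^T\|^2=\|u^T\|^2-\|v^T\|^2$, replacing $Q$ by $Q'$ raises $\sum_T\|v^T\|^2$ by more than $\kappa^2$. This sum is at most $2^L$, so the process stops within $2^L/\kappa^2$ rounds.

Each index $i_t$ is independent of everything drawn before it. Thus a round adds at most $r-1\le\Delta/\kappa^2$ bits of information about $(Q_0,B,V)$, and multiplies $\Delta$ by at most $1+\kappa^{-2}$. Let $W$ consist of all retained samples, and take $\Gamma=(1+\kappa^{-2})^{2^L/\kappa^2}$. ∎

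We now consider sequences of joint laws and suppress the sequence index. The length $n$ may vary arbitrarily along the sequence. Limits are taken along a fixed nonprincipal ultrafilter, so every bounded sequence has a limit. A quantity is $o(n)$ if its ratio to $n$ has limit zero.

Fix a sequence $(Q,B,V)$, and let $B[s]=(R,B_R)$ with $R$ independent of $(Q,B,V)$. A **hint** is a sequence of variables $W$, jointly distributed with these, such that
$$I(W;Q,B,V\mid R)=o(n).$$
Define
$$F(s)=\sup_{\text{hints }W}\ \lim\big\|\mathbb E[V\mid Q,B[s],W]\big\|^2 .$$

**Proposition 5.** Suppose $B\in\{\pm1\}^n$, $V\in[-1,1]^n$ and $H(B\mid Q)=n-o(n)$. Then there are $p_k\ge0$ with $\sum_kp_k\le\lim\|V\|^2$ such that
$$F(s)=\sum_{k=0}^\infty p_ks^k\qquad\text{for all rational }s\in[0,1).$$

*Proof.* Fix $L$ and $\varepsilon$. Let $\Pi:[n]\to[L]$ be an independent uniformly random labelling. For $S\subsetneq[L]$, the set $R_S=\Pi^{-1}(S)$ is $(|S|/L)$-random. Choose a hint $W_S$ for this pattern that attains $F(|S|/L)$ within $\varepsilon$.

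Draw the $W_S$ independently given $(Q,B,V,\Pi)$, each from its conditional law given $(Q,B,V,R_S)$. Then
$$I\big((W_S)_S;Q,B,V\mid\Pi\big)\le\sum_S I(W_S;Q,B,V\mid R_S)=o(n).$$
So $Q_0=(Q,\Pi,(W_S)_S)$ satisfies $H(B\mid Q_0)=n-o(n)$. Apply Lemma 4 to obtain $W$ and the vectors $v^S$.

For each $S\subsetneq[L]$, the tuple consisting of $\Pi$, all the chosen hints and $W$ is a hint for $R_S$, and it contains $W_S$. Hence
$$F(|S|/L)-\varepsilon\le\lim\|v^S\|^2\le F(|S|/L).$$

Put $w_T=\sum_{S\subseteq T}(-1)^{|T\setminus S|}\lim\|v^S\|^2$. For $S_0\subseteq T$ we have
$$\sum_{S,S'\subseteq T:\ S\cap S'=S_0}(-1)^{|S|+|S'|}=(-1)^{|T\setminus S_0|}.$$
Expanding $\|\sum_{S\subseteq T}(-1)^{|S|}v^S\|^2\ge0$ and using (3) therefore gives $w_T\ge-4^L\varepsilon$. Möbius inversion gives $\sum_{T\subseteq S}w_T=\lim\|v^S\|^2$.

Let $\varepsilon\to0$ and take a limit point. We obtain $w_T\ge0$ with
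$$\sum_Tw_T\le\lim\|V\|^2,\qquad \sum_{T\subseteq S}w_T=F(|S|/L)\quad(S\subsetneq[L]).$$
Set $p_k^{(L)}=\sum_{|T|=k}w_T$. When $sL$ is an integer, averaging over $|S|=sL$ yields
$$F(s)=\sum_{k\le sL}p_k^{(L)}\prod_{j=0}^{k-1}\frac{sL-j}{L-j}.$$
The product is at most $s^k$ and tends to $s^k$ as $L\to\infty$. Let $L$ run through a subsequence of the factorials along which every $p_k^{(L)}$ converges. Dominated convergence and Fatou's lemma finish the proof. ∎

## 3. The relay channel

### 3.1 Construction

Let $\mathcal T=\{-1,0,1\}$. For $u\in\mathcal T$, let $\pi^u$ be the point mass at $u$. Let $\pi^*$ be uniform on $\{\pm1\}$. For any law $\pi$ on $\mathcal T$, define its noisy version by $\tilde\pi(w)=(1+\pi(w))/4$. Put
$$d=D(\tilde\pi^*\|\tilde\pi^{1})=D(\tilde\pi^*\|\tilde\pi^{-1})=\tfrac38\log\tfrac98 .$$
For $u\in\mathcal T\cup\{*\}$ and $v\in\mathcal T$, define
$$c(u,v)=-\sum_{w}\tilde\pi^v(w)\log\tilde\pi^u(w)+\frac{\gamma d}{2}\Big(\lambda\,\mathbf 1\{u=\pm1\}+\mu v^2\Big).$$
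The first term lies in $[3/2,7/4]$.

The source input is
$$X=(A,U,G,G')\in\mathcal T\times(\mathcal T\cup\{*\})\times\{\pm1\}\times\mathbb Z_4,$$
and the relay input is $V\in\mathcal T$. Given the inputs, the channel draws four independent variables.

- $B=A$ if $A\neq0$. Otherwise $B$ is a uniform sign.
- $Z=A$ if $A\ne0$. Otherwise $Z$ is $0$ with probability $1-\gamma$ and a uniform sign with probability $\gamma$.
- $\tilde V$ has law $\tilde\pi^V$.
- $N\in\mathbb Z_4$ has law $(1-3\nu,\nu,\nu,\nu)$, where $\nu\in[0,1/4]$ is chosen to make its entropy equal to
$$c(U,V)-\mathbf 1\{A=0\}\,\big(1+h(\gamma)+\gamma\big).$$

For small $\gamma$ this last number lies in $[0,2]$, so $\nu$ exists and is unique. The outputs are
$$Y_r=B,\qquad Y=(Z,\ \tilde V,\ GB,\ G'+N).$$

This defines $\mathcal N(\gamma,\lambda,\mu)$. Its transition probabilities are definable functions of the parameters in $\mathbb R_{\exp}$. Since $\tilde\pi^v$ has entropy $3/2$, the choice of $N$ gives
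$$H(Y\mid X=x,V=v)=\tfrac32+c(u,v). \tag{4}$$

Informally, the source uses $U$ to announce its belief about the relay's next input and pays the logarithmic loss. The destination knows slightly less than the source about that input. The difference produces a gain of order $\gamma$.

### 3.2 An exact multi-letter expression

From here on, letters denote vectors of length $n$. A *strategy* consists of a length $n$, a law of $(A,U)$, and relay maps $V_i=g_i(B_1,\dots,B_{i-1})$. Its value $\Phi$ is given by
$$n\Phi=H(Z,\tilde V)-n\log3-\sum_i\mathbb E\,c(U_i,V_i).$$

**Lemma 6.** $C=\frac32+\log3+\sup\Phi$, where the supremum is over all strategies.

*Proof.* A code with uniform message $M$ induces a strategy. We have $H(Y)\le H(Z,\tilde V)+3n$. By memorylessness and (4),
$$H(Y\mid M)\ge\sum_i\big(\tfrac32+\mathbb E\,c(U_i,V_i)\big).$$
Fano's inequality gives the upper bound.

Conversely, fix a strategy and take $G,G'$ uniform and independent of each other and of $(A,U)$. Then $H(Y)=H(Z,\tilde V)+3n$. The source input and $Y_1,\dots,Y_{i-1}$ determine $B_1,\dots,B_{i-1}$, and hence $V_i$. Thus $H(Y\mid X)=\sum_i(\frac32+\mathbb E\,c(U_i,V_i))$. Restarting the relay every $n$ steps produces an ordinary memoryless channel on blocks, to which Shannon's coding theorem applies. ∎

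For every $a\in\mathcal T^n$, let $\pi_i(a)$ be the law of $V_i$ when the source sends $A=a$. This is defined even if $a$ has probability zero. Define three nonnegative losses:
$$\Lambda_1=n\log3-H(Z),\qquad \Lambda_2=\sum_iH(\tilde V_i\mid Z)-H(\tilde V\mid Z),$$
$$\Lambda_3=\sum_i\mathbb E\,D\big(\tilde\pi_i(A)\,\|\,\tilde\pi^{U_i}\big).$$

Given $A$, the pair $(B,\tilde V)$ is independent of $(U,Z)$. So the first terms of the costs have total expectation $\sum_iH(\tilde V_i\mid A)+\Lambda_3$. Also $H(\tilde V_i\mid Z)-H(\tilde V_i\mid A)=I(\tilde V_i;A\mid Z)$. Therefore
$$n\Phi=\sum_iI(\tilde V_i;A\mid Z)-\Lambda_1-\Lambda_2-\Lambda_3-\frac{\gamma d}{2}\sum_i\Big(\lambda\Pr(U_i=\pm1)+\mu\,\mathbb EV_i^2\Big). \tag{5}$$

### 3.3 Achievability

Take the $A_j$ i.i.d. and symmetric, with $\Pr(A_j=0)=1/(3(1-\gamma))$. Then $Z$ is uniform. Choosing $U=V=0$ gives $\Phi=0$, so $C\ge\frac32+\log3$.

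Now let $k\ge1$ and $n=k+1$. Keep $U_i=V_i=0$ for $i\le k$, and set
$$V_n=B_1\cdots B_k,\qquad U_n=\begin{cases}A_1\cdots A_k&\text{if this product is nonzero},\\ *&\text{otherwise}.\end{cases}$$
All three losses vanish. Moreover $\Pr(U_n=\pm1)=(2/3)^k+O(\gamma)$ and $V_n^2=1$.

The term $I(\tilde V_n;A\mid Z)$ is the expected divergence of $\tilde\pi_n(A)$ from the law of $\tilde V_n$ given $Z$. Consider the event that exactly one of $A_1,\dots,A_k$ is zero and all of $Z_1,\dots,Z_k$ are nonzero. Its probability is $\gamma\frac k2(2/3)^k+O(\gamma^2)$.

On this event $\pi_n(A)=\pi^*$. Given only such a $Z$, however, $V_n=Z_1\cdots Z_k$ with probability $1-O(\gamma)$. So the divergence on this event is $d+O(\gamma)$. By (5),
$$(k+1)\Phi\ge\frac{\gamma d}{2}\Big((k-\lambda)(2/3)^k-\mu\Big)-O(\gamma^2).$$
If $\mu<\Psi(\lambda)$, the bracket is positive for some $k\ge1$. This proves the forward implication in (1).

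### 3.4 An upper bound on the gain

Fix $a\in\mathcal T^n$ and let $O=\{j:a_j=0\}$. On sign vectors that agree with $a$ outside $O$, any real function $\phi$ has an expansion
$$\phi(b)=\sum_{T\subseteq O}\hat\phi_a(T)\prod_{j\in T}b_j .$$
Let $\bar\phi(z)$ be the mean of $\phi(B)$ when the source sends $z$. If $z$ agrees with $a$ outside $O$, then $\bar\phi(z)$ is the same polynomial evaluated at $z$.

Given $A=a$, the $Z_j$ with $j\in O$ are independent, with mean $0$ and variance $\gamma$. Hence
$$\mathbb E\big[(\bar\phi(Z)-\bar\phi(a))^2\mid A=a\big]=\sum_{T\ne\emptyset}\gamma^{|T|}\hat\phi_a(T)^2\le\gamma\operatorname{Var}(\phi(B)\mid A=a). \tag{6}$$
For $\phi=g_i$, write $q_i(a)=\sum_{|T|=1}\hat\phi_a(T)^2$. This lies in $[0,1]$.

**Lemma 7.** There is a fixed continuous function $\psi$ on the laws on $\mathcal T$, vanishing at $\pi^{-1},\pi^0,\pi^1,\pi^*$, such that every strategy satisfies
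$$I(\tilde V_i;A\mid Z)\le\gamma\,\mathbb E\big[d\,q_i(A)+\psi(\pi_i(A))\big]+d\gamma^2 .$$

*Proof.* Describe a law $\pi$ by its mean $f$ and second moment $e$. Then
$$\tilde\pi(\pm1)=\frac{2+e\pm f}{8},\qquad\tilde\pi(0)=\frac{2-e}{4}.$$
These numbers are positive on the whole rectangle $0\le e\le1$, $|f|\le1$. So $\mathcal D(e,f;e',f')=D(\tilde\pi\|\tilde\pi')$ is smooth on the product of two such rectangles. It vanishes on the diagonal, as does its gradient. Consequently, for an absolute constant $K$,
$$\mathcal D(e,f;e',f')\le\mathcal D(e,f;e,f')+K|e'-e|\big(|e'-e|+|f'-f|\big).$$

By Taylor's formula, $\mathcal D(e,f;e,f')=(f'-f)^2\tau(e,f,f')$ with $\tau$ smooth. Convexity in $f'^2$ gives
$$\mathcal D(1,0;1,f')=-\tfrac38\log(1-f'^2/9)\le d\,f'^2 .$$
Thus $\tau(1,0,f')\le d$. After enlarging $K$, we obtain
$$D(\tilde\pi\|\tilde\pi')\le\big[d+K(1-e+|f|)\big](f'-f)^2+K|e'-e|\big(|e'-e|+|f'-f|\big). \tag{7}$$

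Replacing the law of $\tilde V_i$ given $Z$ by another law depending on $Z$ can only increase the expected divergence. Hence
$$I(\tilde V_i;A\mid Z)\le\mathbb E\,D\big(\tilde\pi_i(A)\,\|\,\tilde\pi_i(Z)\big).$$
Use (7) with $\pi=\pi_i(A)$ and $\pi'=\pi_i(Z)$. Applying (6) to $g_i$ and $g_i^2$ gives
$$\mathbb E[(f'-f)^2\mid A]\le\min\{\gamma q_i(A)+\gamma^2,\ \gamma(e-f^2)\},\qquad \mathbb E[(e'-e)^2\mid A]\le\gamma e(1-e).$$
By Cauchy–Schwarz, the lemma holds with
$$\psi(\pi)=K(1-e+|f|)(e-f^2)+2K\sqrt{e(1-e)}.\qquad ∎$$

### 3.5 The converse

Let $\mu\ge\Psi(\lambda)$, and suppose the left side of (1) fails. Then there are $\varepsilon>0$ and a sequence of strategies with $\gamma\to0$ and $\Phi\ge\varepsilon\gamma$. Put
$$x=\lim\|\mathbb E[V\mid A]\|^2,\qquad\sigma=\lim\|V\|^2,\qquad q=\lim\frac1n\sum_i\mathbb E\,q_i(A).$$

**Step 1: the losses vanish.** By (5) and Lemma 7,
$$\Lambda_1+\Lambda_2+\Lambda_3=O(\gamma n)=o(n).$$
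Pinsker's inequality applied to $\Lambda_3$ shows that the total variation distance between $\pi_i(A)$ and $\pi^{U_i}$ tends to zero in expectation, on average over $i$. It follows that
$$\frac1n\sum_i\mathbb E\,\psi(\pi_i(A))\to0,\qquad\frac1n\sum_i\Pr(U_i=\pm1)\to x .$$
Divide (5) by $n\gamma$ and use Lemma 7 again:
$$\varepsilon\le\tfrac d2\,(2q-\lambda x-\mu\sigma). \tag{8}$$

**Step 2: $A$ is nearly an erased copy of $B$.** We have
$$H(A)\ge H(Z)-n(h(\gamma)+\gamma)=n\log3-o(n).$$
Let $\Sigma=\{j:A_j\ne0\}$, so that $A$ is equivalent to $(\Sigma,B_\Sigma)$. If $A$ were uniform, $B$ would be uniform and $\Sigma$ would be an independent $\frac23$-random set. The actual law of $(\Sigma,B)$ has divergence $n\log3-H(A)=o(n)$ from that law. By the chain rule, $H(B)=n-o(n)$, and the law of $\Sigma$ given $B$ has expected divergence $o(n)$ from the law of a $\frac23$-random set.

Marton's transportation inequality [23] implies that a law on $\{0,1\}^n$ at divergence $D$ from a product law can be coupled to it with expected Hamming distance at most $\sqrt{nD}$. Apply this conditionally on $B$. We obtain a $\frac23$-random set $R$, independent of $B$, with $\mathbb E|R\triangle\Sigma|=o(n)$.

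Let $E=(R\triangle\Sigma,\,B_{R\triangle\Sigma})$. Then $H(E)=o(n)$. Given $E$, the variables $A$ and $B[2/3]=(R,B_R)$ determine each other.

Recall that $V$ is a function of $B$. Apply Proposition 5 with $Q$ constant. It gives $F(s)=\sum_kp_ks^k$ with $\sum_kp_k\le\sigma$.

**Step 3: $F(2/3)\le x$.** Let $W$ be any hint for $R$. Realize it conditionally independently of all other variables given $(B,R)$, and keep the noise in $\tilde V$ independent. Put $W'=(W,E)$. Then
$$I(\tilde V;W'\mid A)\le I(W;B\mid R)+H(E)=o(n).$$
To see this, first reveal $E$ at a cost of at most $H(E)$. The pair $(A,E)$ determines $R$, so $I(\tilde V;W\mid A,E)\le I(\tilde V,A,E;W\mid R)\le I(B;W\mid R)$.

Also $H(A\mid Z)\le nh(\gamma)=o(n)$, because $Z$ and the set $\{j:Z_j\ne A_j\}$ determine $A$. Hence
$$\begin{aligned}\sum_iI(\tilde V_i;W'\mid A)&\le\sum_iH(\tilde V_i\mid Z)-H(\tilde V\mid A,W')\\&=\Lambda_2+I(\tilde V;A\mid Z)+I(\tilde V;W'\mid A)=o(n).\end{aligned}$$
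The conditional mean of $\tilde V_i$ given $V_i$ is $V_i/4$. So (2) gives
$$\big\|\mathbb E[V\mid A,W']-\mathbb E[V\mid A]\big\|\to0 .$$
Since $(A,W')$ determines $(B[2/3],W)$, we get $\lim\|\mathbb E[V\mid B[2/3],W]\|^2\le x$.

**Step 4: $F(\frac23+\frac\theta3)\ge x+\theta q$ for rational $\theta\in(0,1)$.** Let $R'$ be an independent $\theta$-random set. Then $R\cup R'$ is $(\frac23+\frac\theta3)$-random. The pair $(R,R')$ is independent of $B$, so $(R,R',E)$ is a hint for the pattern $R\cup R'$. Together with $B_{R\cup R'}$, this hint determines $(A,R',B_{R'})$.

Conditioning on $(A,R',B_{R'})$ retains exactly the terms with $T\subseteq R'$ in the expansion of Section 3.4. Keeping only $|T|\le1$ in Parseval's identity gives
$$\big\|\mathbb E[V\mid A,R',B_{R'}]\big\|^2\ge\big\|\mathbb E[V\mid A]\big\|^2+\frac\theta n\sum_i\mathbb E\,q_i(A),$$
as required.

**Step 5: contradiction.** Steps 3 and 4 give $\theta q\le F(\frac23+\frac\theta3)-F(\frac23)$. Letting $\theta\to0$ yields
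$$2q\le\sum_kp_k\,k\,(2/3)^k .$$
We also have $x\ge\sum_kp_k(2/3)^k$ and $\sigma\ge\sum_kp_k$. Substituting in (8),
$$\varepsilon\le\frac d2\sum_kp_k\Big((k-\lambda)(2/3)^k-\mu\Big)\le0 .$$
This contradiction proves (1).

### 3.6 Capacity is not tame

Suppose $C$ were tame. By (1), $\Psi(\lambda)$ is the least $\mu>0$ for which
$$\lim_{\gamma\to0}\frac{C(\mathcal N(\gamma,\lambda,\mu))-\frac32-\log3}{\gamma}=0 .$$
So $\Psi$ would be definable in the same o-minimal structure, and so would its set of points of non-differentiability.

In the maximum defining $\Psi$, term $k+1$ is at least term $k$ exactly when $\lambda\ge k-2$. Thus $\Psi$ is affine with slope $-(2/3)^k$ on $(k-3,k-2)$ for each $k\ge3$. Its points of non-differentiability are exactly $1,2,3,\dots$. This set is not a finite union of points and intervals, which proves Theorem 1. ∎

## 4. Interference and broadcast channels

### 4.1 A common lemma

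Now let $B,V\in\{\pm1\}^n$. Let $\hat V$ be $V$ multiplied coordinatewise by independent signs of mean $\eta$. All noises and erasure patterns are independent.

The function $J(m)=1-h(\frac{1+m}2)$ has the expansion $\sum_{j\ge1}c_jm^{2j}$, with $c_j>0$, $\sum_jc_j=1$ and $c_1=1/(2\ln2)>\frac12$. Hence $c_1m^2\le J(m)\le c_1m^2(1+m^2)$, and
$$J(m)\le m^2,\qquad J(\eta m)\ge(m^2-\eta^2)J(\eta). \tag{9}$$

For jointly distributed $(Q,B,V)$ define
$$\delta=1-\tfrac1nH(B\mid Q),\qquad\alpha=\tfrac1nI(V;\hat V\mid Q,B[\tfrac14]),\qquad\beta_s(t)=\tfrac1nI(V;V[t]\mid Q,B[s]).$$

The derivative $\beta_s'(t)$ is the average over $i$ of the entropy of $V_i$ given $Q$, $B[s]$ and the other coordinates of $V[t]$. It is nonincreasing, so $\beta_s$ is concave and $\beta_s(t)\ge t\beta_s'(t)$. Conditioning reduces entropy, so for any further variable $W$,
$$\frac{\beta_s(t)}t\ge1-\frac1n\sum_i\mathbb E\,J(m_i),\qquad m=\mathbb E[V\mid Q,B[s],V[t],W]. \tag{10}$$
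Along any sequence with $t\to0$, the variable $V[t]$ is a hint.

For any hint $W$, conditioning on $W$ changes $H(\hat V\mid Q,B[\frac14])$ by $o(n)$. Subadditivity then gives
$$\alpha\le J(\eta)-\frac1n\sum_i\mathbb E\,J(\eta m_i)+o(1),\qquad m=\mathbb E[V\mid Q,B[\tfrac14],W]. \tag{11}$$

Let $\varphi$ be the piecewise linear interpolation of $x^2$ at the points $2^{-k}$, $k\ge0$, with $\varphi(0)=0$. It is convex and increasing. On $(0,1]$ it exceeds $x^2$ except at those points.

**Lemma 8.** Fix $x,y\in[0,1]$ and $\eta\in(0,1)$. Suppose a sequence has $\delta\to0$, $t\to0$, $\lim\alpha\ge(1-y)J(\eta)$ and $\lim\beta_{1/2}(t)/t\le1-x$. Then $\varphi(x)\le y+\eta^2$.

*Proof.* By (9) and (10), $F(\frac12)\ge x$. By (9) and (11), $F(\frac14)\le y+\eta^2$. Proposition 5 and Jensen's inequality give
$$F(\tfrac14)=\sum_kp_k\varphi(2^{-k})\ge\varphi(F(\tfrac12))\ge\varphi(x).\qquad ∎$$

The *parity input* has $n=k$, $Q$ constant, $B$ uniform, and every $V_i$ equal to $B_1\cdots B_k$. It satisfies
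$$\delta=0,\qquad\beta_{1/2}(t)\le t(1-2^{-k}),\qquad\lim_{\eta\to0}\alpha/J(\eta)=1-4^{-k}. \tag{12}$$
Indeed, given $B[s]$, the parity is known with probability $s^k$ and is otherwise uniform. In the latter case $\hat V$ has density $1+O(\eta^2)$ with respect to the uniform law. Its entropy is then $k-O(\eta^4)$, so it carries $kJ(\eta)-O(\eta^4)$ bits about the parity.

### 4.2 Proof of Theorem 2

Let $\eta,t\in(0,\frac14]$ and $x,y\in(0,1)$. Write $p=\frac14+(1-y)J(\eta)$ and $\beta=\beta_{1/2}(t)$. For each model we specify a channel and a rate vector, both definable from these parameters. Call $(\eta,t,x,y)$ *feasible* if the vector lies in the capacity region. We verify two facts.

1. Feasibility yields a law of $(Q,B,V)$ with $\delta\le5t$, $\alpha\ge(1-y)J(\eta)-5t$ and $\beta/t\le1-x+t$.
2. If $x=2^{-k}$ and $y>4^{-k}$, then for all small $\eta$ the parameters are feasible for every $t$.

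These facts prove the theorem. Consider the set of $x\in(0,1)$ such that, for every $y\in(x^2,1)$, there are arbitrarily small $\eta$ for which all $t$ are feasible. By fact 1 and Lemma 8, its elements satisfy $\varphi(x)\le x^2$. By fact 2, the set is therefore exactly $\{2^{-k}:k\ge1\}$. Tameness would make this set definable in an o-minimal structure, which is impossible.

**(a) Interference channel.** The inputs are $X_1=(B,V)$ and signs $X_2,X_3$. The outputs are
$$Y_1=B,\qquad Y_2=\big(B[\tfrac12],(VX_2)[t]\big),\qquad Y_3=\big(B[\tfrac14],\hat V,BX_3\big).$$
The rate vector is $(1,tx,p)$. For independent block inputs and constant $Q$,
$$\begin{aligned}I(X_1;Y_1)&=n(1-\delta),\\ I(X_2;Y_2)&\le n(t-\beta),\\ I(X_3;Y_3)&\le n-H(B\mid B[\tfrac14],\hat V)\le n(\delta+\tfrac14+\alpha).\end{aligned} \tag{13}$$
Fano's inequality gives fact 1.

Equality holds throughout (13) if $B,X_2,X_3$ are uniform and $V$ is a function of $B$. Code over blocks with the parity input and treat interference as noise. Then (12) gives fact 2.

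**(b) Broadcast channel.** The input is $X=(B,V,G,G')\in\{\pm1\}^4$. The outputs are
$$Y_1=(G,B),\qquad Y_2=\big(G,B[\tfrac14],\hat V,G'[1-p]\big),\qquad Y_3=\big(G[\tfrac34],B[\tfrac12],V[t]\big).$$
The common message $M_0$ has rate $\frac34+tx$. The message for receivers 1 and 2 has rate $1$.

Given a code, put $Q=(M_0,G)$ and $r=H(G\mid M_0)/n$. By the chain rule, revealing an $s$-random set of coordinates retains at least a fraction $s$ of a vector's conditional entropy. Therefore
$$I(X;Y_3\mid M_0)\ge n\big(\tfrac34r+\tfrac12(1-\delta)+\beta\big).$$
Also $I(X;Y_3)\le n(\frac34+\frac12+t)$. Up to vanishing terms, Fano's inequality at the three receivers gives
$$1\le r+1-\delta,\qquad1\le r+\tfrac14+\alpha+1-p,\qquad tx\le t-\beta-\tfrac34r+\tfrac12\delta .$$
With the same convention, $\delta\le r$ and $\beta+r/4\le t(1-x)$. In particular $r\le4t$, and fact 1 follows.

For fact 2, use superposition coding on blocks of length $k$. The cloud variable consists of independent uniform sign vectors $G$ and $X'$. Take $B,G'$ independent and uniform, and set $V_i=X'_iB_1\cdots B_k$. Let $\alpha,\beta$ be those of the parity input.

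Per letter, the cloud variable has mutual information $\frac34+t-\beta$ with $Y_3$, and at least $1$ with each of $Y_1,Y_2$. Given the cloud variable, the input has mutual information $1$ with $Y_1$ and $\frac14+\alpha+1-p$ with $Y_2$. By (12), these values support the required rates. ∎

### 4.3 Proof of Theorem 3

User 0 has input $(B,V)$ and output $B$. Each other user has one sign as input, denoted by $X$ in its own row below. Take $\eta=\frac12$, and let $s$ range over $\{0,\frac14,\frac12\}$. For $x\in(0,1)$ put
$$a_0=x,\qquad a_{1/4}=x(1-x^2),\qquad a_{1/2}=x(1-x).$$

| Users | Output | Target rate |
|---|---|---|
| user 0 | $B$ | $1$ |
| one for each $s$ | $(B[s],(VX)[\frac12])$ | $(1-a_s)/2$ |
| one for each $s$ | $(B[s],V,BX)$ | $s+a_s$ |
| one more | $(B[\frac14],\hat V,BX)$ | $\frac14+a_{1/4}J(\frac12)$ |

The channel does not depend on $x$. We show that the target vector lies in its capacity region exactly when $x=2^{-k}$ for some $k\ge1$. The target is polynomial in $x$, so this proves the theorem.

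If $x=2^{-k}$, use blocks of length $2^k$ with $B$ uniform, $V_1=B_1\cdots B_k$, and all other $V_i=1$. Then $\beta_s(t)=ta_s$ and $\alpha=a_{1/4}J(\frac12)$. With uniform inputs for the other users, treating interference as noise attains the targets, as in (13).

Conversely, suppose the targets lie in the capacity region. The bounds used in (13) give a sequence with $Q$ constant, $\delta\to0$, and
$$\beta_s(\tfrac12)\le\tfrac12a_s+o(1),\qquad\beta_s(1)\ge a_s-o(1),\qquad\alpha\ge a_{1/4}J(\tfrac12)-o(1).$$
Concavity gives $\beta_s(t)\le ta_s+o(1)$, uniformly for $t\le\frac12$. Let $t\to0$ slowly enough that $\lim\beta_s(t)/t\le a_s$. By (9) and (10),
$$F(s)\ge1-a_s\qquad\text{for }s\in\{0,\tfrac14,\tfrac12\}. \tag{14}$$

Next write $\bar J(m)=J(m/2)/J(\frac12)=\sum_j\bar c_jm^{2j}$. Since $J(\frac12)>\frac18$, we have $\bar c_j\le c_j/2$ for $j\ge2$. Hence
$$m^2-\bar J(m)=\sum_{j\ge2}\bar c_j(m^2-m^{2j})\le\tfrac12\big(m^2-J(m)\big),$$
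that is, $m^2\le2\bar J(m)-J(m)$.

Take any hint at $s=\frac14$, adjoin $V[t]$ to it, and let $m$ be the resulting conditional mean of $V$. By (10), the limiting average of $\mathbb EJ(m_i)$ is at least $1-a_{1/4}$. By (11), that of $\mathbb E\bar J(m_i)$ is at most $1-a_{1/4}$. Thus $F(\frac14)\le1-a_{1/4}$.

Combining this with (14) and Proposition 5,
$$\begin{aligned}\sum_{k\ge1}p_k(2^{-k}-x)^2+x^2\Big(1-\sum_{k\ge0}p_k\Big)&=F(\tfrac14)-2xF(\tfrac12)+x^2-(1-x)^2F(0)\\&\le(1-x+x^3)-2x(1-x+x^2)+x^2-(1-x)^3\\&=0.\end{aligned}$$
So $\sum_kp_k=1$, and $p_k=0$ whenever $k\ge1$ and $2^{-k}\neq x$. Finally $p_0\le F(\frac14)<1$. Hence $x=2^{-k}$ for some $k\ge1$. ∎

## 5. Scope

Theorem 1 settles negatively the existence of a single-letter formula, with bounded auxiliary alphabets, for the general relay channel. Every upper or lower bound of that form is loose for some channel, and so is each of its fixed multi-letter extensions. The theorem also confirms Agarwal's speculation [11] about memoryless networks.

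We do not claim that capacity is impossible to approximate algorithmically. The results do not cover the Gaussian or primitive relay channel, the two-user interference channel, or the two-receiver broadcast channel.
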